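\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bk{{\mathbf k}}
\def\ovl{\overleftarrow}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Homeomorphism classes of geometric Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify geometric Lorenz attractors up to homeomorphism. Two of them are homeomorphic if and only if their flows are topologically equivalent, and this happens if and only if their Lorenz maps are related by an explicit partial action of $\GL_2(\Z)$. In particular, the kneading invariant is not a topological invariant of the attractor, not even up to mirror symmetry. Among symmetric attractors it is one, apart from a countable and non-empty set of exceptions.
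\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1979, Williams \cite{Wi} described geometric Lorenz attractors as inverse limits of semiflows on branched surfaces. These attractors had been proposed in \cite{Gu,ABS} as models for the equations of Lorenz \cite{Lo}, and Tucker \cite{Tu} later confirmed the model for the classical parameters. The return map of the semiflow is an interval map $f$ with two increasing branches. The attractor $\Lambda_f$ is determined by the \emph{kneading invariant} of $f$, that is, by the two one-sided itineraries of the discontinuity.

Williams proved a partial converse: if two Lorenz attractors are homeomorphic by a homeomorphism \emph{close to the identity}, then their kneading invariants agree. See \cite{GW,Ra} for related results on the flows. For arbitrary homeomorphisms, the strongest result we know of is due to Klinshpont \cite{Kl}, who constructed an invariant distinguishing a continuum of attractors (also for models with several discontinuities). To our knowledge it has remained open which Lorenz attractors are homeomorphic, and in particular whether the space $\Lambda_f$ determines the kneading invariant up to mirror symmetry. This is the Lorenz counterpart of the Ingram conjecture, proved by Barge, Bruin \& \v{S}timac \cite{BBS}, which says that the inverse limit space of a tent map determines the slope.

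Here we give the complete classification. The itineraries of periodic orbits of $f$ are words in two letters $a,b$, so they define conjugacy classes in the free group of rank two, on which $\GL_2(\Z)$ acts by outer automorphisms. Write $g=M\cdot f$ if the matrix $M$ carries the classes of $f$ onto those of $g$. Theorem~\ref{thm:main} states that $\Lambda_f$ and $\Lambda_g$ are homeomorphic if and only if $g=M\cdot f$ for some $M\in\GL_2(\Z)$, and that in this case the two flows are topologically equivalent. It also lists the members of each class: $M\cdot f$ exists exactly when $M$ maps the cone over the rotation interval of $f$ into the open positive quadrant, and it is then obtained from $f$ by finitely many explicit moves.

It follows that closeness to the identity cannot be omitted from Williams' theorem. Corollary~\ref{cor:markov} gives two Markov Lorenz maps, with constant slopes $1.60\ldots$ and $1.70\ldots$, whose attractors are homeomorphic. Distinct kneading invariants with homeomorphic attractors can be arbitrarily close to each other, and no real-valued Borel invariant classifies the attractors in the way the slope classifies tent inverse limits (Corollary~\ref{cor:borel}). For maps with the symmetry of the Lorenz equations, the analogue of the Ingram conjecture holds outside a countable set of slopes, but it does fail for some pairs (Theorem~\ref{thm:sym}).

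Our starting point is an idea of Alvin, Anu\v{s}i\'c, Bruin \& \v{C}in\v{c} \cite{AABC}. In their characterisation of the unimodal inverse limits all of whose folding points are endpoints (see also \cite{AC}), the local topology at a point is read off from the \emph{monotone pull-backs} of intervals along its backward orbit. In a Lorenz attractor a monotone pull-back produces a disc, and the same pull-backs, cut at the discontinuity, produce many half-discs attached to the unstable manifold of the singularity. So a homeomorphism cannot send a point with a monotone pull-back into this unstable manifold, even when the latter is dense. This restricts the words that can be read along the image of a path, and the restriction is strong enough to recover all periodic words.

Several other ingredients have predecessors. Periodic words in the fundamental group of the branched surface, and the branching along the unstable manifold, already appear in \cite{Wi}. The fact that the attractor has the shape of a figure eight is known, see e.g.\ \cite{BS}. Our moves are time changes in the spirit of Parry \& Sullivan \cite{PS}. Those with $\eps=1$ in Definition~\ref{def:move} are the familiar inducing steps for Lorenz maps and their inverses, cf.\ \cite{GS}; the moves with $\eps=-1$, which turn one wing of the attractor over, appear to be new. The form of the answer resembles the classification of Denjoy continua by Fokkink and by Barge \& Williams, see \cite{BW}.

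Section~\ref{sec:prel} fixes the notation and describes $\Lambda_f$ as a quotient of a symbolic suspension. In Section~\ref{sec:pull} we study pull-backs and paths. Section~\ref{sec:homeo} contains the classification and its consequences. The facts on rotation intervals needed for the consequences are collected in Appendix~\ref{app}.

\section{Preliminaries and notation}\label{sec:prel}

Let $I=[l,r]$, $c\in(l,r)$, $I_a:=[l,c]$ and $I_b:=[c,r]$. Consider continuous strictly increasing maps $f_a:I_a\to I$ and $f_b:I_b\to I$ with $f_a(c)=r$ and $f_b(c)=l$. Together they define a map $f:I\setminus\{c\}\to I$. We call $f$ a \emph{Lorenz map} if
\begin{itemize}
\item[(L1)] $f_a(x)>x$ on $I_a$ and $f_b(x)<x$ on $I_b$;
\item[(L2)] $f$ is topologically transitive and its periodic points are dense.
\end{itemize}
No smoothness is assumed, and we identify Lorenz maps which are conjugate by an increasing homeomorphism. Transitivity gives $f(l)\le f(r)$, since otherwise the interval $(f(r),f(l))$ would have no preimage.

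We call $f$ \emph{classical} if it is $C^1$ away from $c$, with $\inf f'>\sqrt2$ and $l<f(l)<c<f(r)<r$. Such maps satisfy (L1). Williams' proof that they are locally eventually onto \cite{Wi} shows that every interval contains subintervals which are mapped homeomorphically onto $(l,c)$ and onto $(c,r)$ by iterates of $f$. So they satisfy (L2) as well.

\subsection{Symbolic dynamics}
For a word $w=w_1\dots w_n$ in the letters $a,b$, let $f_w:=f_{w_n}\circ\dots\circ f_{w_1}$ and let $I_w$ be its domain. The word is \emph{admissible} if $I_w$ is a non-degenerate interval; the empty word counts as admissible. We have
\begin{equation}\label{eq:shrink}
\max_{|w|=n}|I_w|\to0\quad\text{as }n\to\infty.
\end{equation}
Otherwise all iterates of $f$ would be defined on some interval. Between two periodic points of this interval, some iterate would be an increasing self-homeomorphism with dense periodic points, hence the identity. This contradicts transitivity.

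Let $\Sigma_f\subset\{a,b\}^{\Z}$ consist of the sequences with only admissible subwords, and let $\sigma$ be the shift. By \eqref{eq:shrink}, the formula $\{\xi(s)\}=\bigcap_n I_{s_0\dots s_n}$ defines a continuous map $\xi:\Sigma_f\to I$ with $\xi(\sigma s)=f_{s_0}(\xi(s))$. Every admissible word occurs in the itinerary of a periodic point, so $\xi$ maps $\{s:s_0=i\}$ onto $I_i$. For each letter $i$ and each $n\geq1$ there is exactly one admissible word $w$ of length $n$ with $w_1=i$ and $c\in I_w$. Hence there are one-sided sequences $\nu_a,\nu_b$ such that
\begin{equation}\label{eq:knead}
\xi(s)=c\quad\Longrightarrow\quad s_0s_1s_2\ldots=\nu_{s_0}.
\end{equation}
The pair $(\nu_a,\nu_b)$ is the \emph{kneading invariant}. For maps satisfying \eqref{eq:shrink}, the kneading invariant, the set of admissible words and the conjugacy class determine each other, see \cite{HS}.

A non-empty word is \emph{periodic} if all its powers are admissible. Let $P_f$ be the set of periodic words, and $[P_f]$ the set of their conjugacy classes in the free group $G=\langle a,b\rangle$. The admissible words are the subwords of elements of $P_f$, so $[P_f]$ determines $f$. By Nielsen's theorem \cite{Ni}, abelianisation gives an isomorphism from the outer automorphism group of $G$ onto $\GL_2(\Z)$. Thus $\GL_2(\Z)$ acts on conjugacy classes of $G$, compatibly with its action on the column vectors $(|w|_a,|w|_b)$ of exponent sums.

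\begin{definition}\label{def:action}
For Lorenz maps $f,g$ and $M\in\GL_2(\Z)$ we write $g=M\cdot f$ if $M[P_f]=[P_g]$. The \emph{rotation interval} $\Rot(f)$ is the closed convex hull of $\{|w|_b/|w|:w\in P_f\}$, and the \emph{rotation cone} is
$$
C_f:=\{t(1-\rho,\rho):t>0,\ \rho\in\Rot(f)\}.
$$
\end{definition}

By (L1), runs of a single letter in admissible words have bounded length, so $C_f\subset(0,\infty)^2$. If $M\cdot f$ exists, then it is unique and $C_{M\cdot f}=MC_f$.

\subsection{The attractor}
The \emph{template} $K_f$ is made of two \emph{strips} $I_a\times[0,1]$ and $I_b\times[0,1]$, whose points we write as $(x,t)_a$ and $(x,t)_b$, by identifying
$$
(c,t)_a=(c,t)_b\ \text{ for }0\le t\le\tfrac12,\qquad (x,1)_i=(f_i(x),0).
$$
The lower halves of the strips form the rectangle $I\times[0,\frac12]$, where we omit the index. The \emph{singularity} is $O:=(c,\frac12)$. Moving upwards with speed
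$$
v(x,t):=\min\{1,\ 4|x-c|+4|t-\tfrac12|\}
$$
defines a semiflow $\phi_t$ on $K_f$ whose only rest point is $O$. As in \cite{Wi}, the \emph{geometric Lorenz attractor} is the inverse limit of this semiflow,
$$
\Lambda_f:=\{x:\R\to K_f\ :\ \phi_t(x(u))=x(u+t)\text{ for all }u\in\R,\ t\ge0\},
$$
with the compact-open topology. It carries the flow $(\hat\phi_tx)(u):=x(u+t)$ and the projection $\pi(x):=x(0)$. The rest point is denoted by $\hat O$. The flows on $\Lambda_f$ and $\Lambda_g$ are \emph{topologically equivalent} if some homeomorphism $\Lambda_f\to\Lambda_g$ takes orbits to orbits and preserves their direction.

Let $S_f$ be the suspension of $\Sigma_f$, that is, $\Sigma_f\times\R$ with $(s,t+1)=(\sigma s,t)$. For $y=(s,t)$ we write $y+u:=(s,t+u)$. The formula $p(s,t):=(\xi(s),t)_{s_0}$, $0\le t\le1$, defines a continuous surjection $p:S_f\to K_f$. Put $Z_f:=p^{-1}(O)$. The \emph{side} of a point $(s,\frac12)\in Z_f$ is the letter $s_0$, and the \emph{age} of $y\in S_f$ is
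$$
\tau(y):=\inf\{u\ge0:y-u\in Z_f\}\in[0,\infty].
$$
The next lemma shows in particular that the choice of the speed $v$ is immaterial.

\begin{lemma}\label{lem:model}
There is a continuous surjection $q:S_f\to\Lambda_f$ which maps $Z_f$ to $\hat O$, and every maximal piece of a flow line in $S_f\setminus Z_f$ onto an orbit, preserving the direction. Moreover, $q(y)=q(y')$ if and only if $\tau(y)=\tau(y')$ and $p(y-u)=p(y'-u)$ for all $0\le u<\tau(y)$.
\end{lemma}

\begin{proof}
The function $v\circ p$ is continuous, uniformly Lipschitz along flow lines, and vanishes exactly on $Z_f$. Moving along flow lines with this speed defines a continuous flow $\psi_t$ on $S_f$, and $p\circ\psi_t=\phi_t\circ p$ for $t\ge0$. Put $q(y)(t):=p(\psi_ty)$. Given $x\in\Lambda_f$ and $T>0$, choose $y$ with $p(y)=x(-T)$. Then $q(\psi_Ty)$ agrees with $x$ on $[-T,\infty)$. So the compact image of $q$ is dense, and $q$ is onto.

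The point $q(y)$ is determined by its restriction to $t\le0$. For $y\notin Z_f$ this restriction is the path $u\mapsto p(y-u)$, $0\le u<\tau(y)$, reparametrised by $du=-v\,dt$. Each of the two parametrised paths determines the other, which proves the last statement.
\end{proof}

\section{Pull-backs and paths}\label{sec:pull}

Let $X:=\pi^{-1}(I\times\{0\})$, and for $x\in X$ write $\pi(x)=(x_0,0)$. The speed is $1$ near $I\times\{0\}$, so $(x,t)\mapsto\hat\phi_t(x)$ embeds $X\times(-\frac14,\frac14)$ as an open subset of $\Lambda_f$.

By (L1), the only way to arrive at $(l,0)$ is along the edge of strip $b$ which issues from $O$. Hence $X$ has exactly one point $\hat l$ over $l$, and likewise exactly one point $\hat r$ over $r$. The \emph{unstable manifold} $W_f$ consists of $\hat O$ and the orbits of $\hat l$ and $\hat r$. Every $x\notin W_f$ has completed infinitely many crossings of strips in the past. We list them in the \emph{backward itinerary} $\ovl x=\ldots s_{-2}s_{-1}$. Its finite suffixes are admissible because $q$ is onto. The points of $X\setminus W_f$ correspond bijectively to the infinite backward orbits of $f$.

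The following notion is adapted from \cite{AABC}.

\begin{definition}\label{def:pull}
An open interval $J\subset(l,r)$ has a \emph{monotone pull-back} along $s=\ldots s_{-2}s_{-1}$ if there are open intervals $J_n\subset I_{s_{-n}}$, $n\geq1$, with $f(J_n)=J_{n-1}$, where $J_0=J$. In this case
$$
A(J,s):=\{x\in X\setminus W_f:x_0\in J,\ \ovl x=s\}
$$
is an open arc which projects homeomorphically onto $J$. A point of $\Lambda_f$ is \emph{regular} if its orbit meets such an arc.
\end{definition}

\begin{lemma}\label{lem:per}
Every periodic point of $f$ has a neighbourhood with a monotone pull-back along its periodic itinerary, so the corresponding closed orbit consists of regular points. Moreover, there are infinitely many sequences $s$ along which some open interval containing $c$ has a monotone pull-back.
\end{lemma}

\begin{proof}
Let $x$ be periodic with itinerary $ww\ldots$ Its orbit avoids $c$, and hence $l$ and $r$. So $x$ lies in the interior $J$ of $I_w$. By \eqref{eq:shrink}, $f_w$ maps no one-sided neighbourhood of $x$ in $I_w$ into itself. Thus $f_w(J)\supset J$, and $J$ has a monotone pull-back along $\ldots ww$.

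Again by \eqref{eq:shrink}, there is a first $n\ge0$ with $c\in f^n(J)$. The interval $f^n(J)$ has a monotone pull-back along a sequence of the form $\ldots wwu$. There are infinitely many periodic orbits, and different orbits give different sequences.
\end{proof}

Call a point $x\in\Lambda_f$ \emph{planar} if it has an open neighbourhood in which the path component of $x$ embeds in $\R^2$. This property is preserved by all homeomorphisms, in particular by the flow.

\begin{proposition}\label{prop:planar}
Every regular point is planar, and no point of $W_f$ is planar.
\end{proposition}

\begin{proof}
Let $x\in A(J,s)$ and $U_0:=\{y\in X:y_0\in J\}$. Let $U_n$ consist of the points of $U_0$ whose last $n$ crossings were complete crossings of the strips $s_{-n},\dots,s_{-1}$. Assume inductively that the $n$-th backward return to $X$ is continuous on $U_n$, with values over $J_n$. The strip through which a point $z\in X$ has arrived is the one containing $z(-\frac14)$, and this is a locally constant function of $z$. If $z_0\in J_n$ and this strip is $s_{-n-1}$, then the orbit runs in it over a point of $J_{n+1}$. Since $c\notin J_{n+1}$, the strip is crossed completely, in a time that depends continuously on $z$. So $U_{n+1}$ is open and closed in $U_n$, and the induction continues.

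It follows that the component of $x$ in $U_0$ is $\bigcap_nU_n=A(J,s)$. Hence the path component of $x$ in the neighbourhood $U_0\times(-\frac14,\frac14)$ is an open disc.

Next take three different sequences $s$, with intervals $J\ni c$, from Lemma~\ref{lem:per}. For each of them, $J':=f(J\cap(c,r))$ has left endpoint $l$ and a monotone pull-back along $sb$. Since $X$ is compact and $\hat l$ is its only point over $l$, one end of the arc $A(J',sb)$ converges to $\hat l$. The three arcs are disjoint, so $X$ contains arbitrarily small triods with vertex $\hat l$. The product of a triod and an interval does not embed in the plane. Thus $\hat l$ is not planar, and similarly $\hat r$ is not. The same then holds on their orbits. Finally, in every open neighbourhood of $\hat O$ the path component of $\hat O$ contains points of the orbit of $\hat l$. So $\hat O$ is not planar either.
\end{proof}

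Let $B$ be the bouquet of two oriented circles $a$ and $b$, each parametrised by $[0,1]$, so that $\pi_1(B)=G$. Define $\kappa:K_f\to B$ by sending $(x,t)_i$ to the point of the circle $i$ with parameter $\max\{0,2t-1\}$. This map collapses the contractible subcomplex $I\times[0,\frac12]$ and then the horizontal direction of the two remaining bands, so it is a homotopy equivalence. Put $\lambda_f:=\kappa\circ\pi:\Lambda_f\to B$.

We join each point of $B$, with parameter $t\in[0,1)$, to the vertex by the arc $[0,t]$ of its circle. For a path $\gamma$ in $\Lambda_f$, let $[\gamma]\in G$ be the class of $\lambda_f\circ\gamma$ closed up by these arcs. For an orbit segment from $X$ to $X$, this is the list of strips it crosses.

Call an element of $G$ \emph{$f$-legal} if it equals $u^{-1}v$ for admissible words $u,v$. After cancelling the common prefix of $u$ and $v$, this expression is reduced. Hence subwords of reduced legal words are legal, and in a reduced legal word no positive letter precedes a negative one.

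\begin{lemma}\label{lem:legal}
If $\gamma$ is a path in $\Lambda_f\setminus W_f$, then $[\gamma]$ is $f$-legal.
\end{lemma}

\begin{proof}
Lift the map $(t,u)\mapsto\lambda_f(\hat\phi_{-u}\gamma(t))$, defined on $[0,1]\times[0,\infty)$, to the universal cover of $B$, which is the Cayley tree of $G$. For fixed $t$ the lift moves against the orientation of the edges, so it never backtracks. It is unbounded since $\gamma(t)\notin W_f$. Thus it traces a geodesic ray to an end $e(t)$ of the tree.

For $t'$ near $t$, the two rays start at nearby points and, at a fixed large value of $u$, pass through nearby points far from the start. So $e$ is continuous. The space of ends is totally disconnected, and therefore $e$ is constant.

We can choose the lift so that the rays for $t=0$ and $t=1$ have first vertices $1$ and $[\gamma]$. From there they spell the inverses of the backward itineraries of $\gamma(0)$ and $\gamma(1)$. The rays merge, so $u^{-1}=[\gamma]v^{-1}$ for some suffixes $u$ and $v$ of these itineraries.
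\end{proof}

\section{Homeomorphic and non-homeomorphic attractors}\label{sec:homeo}

\subsection{Periodic words}
We begin by attaching an automorphism of $G$ to a homeomorphism.

\begin{lemma}\label{lem:auto}
Let $h:\Lambda_f\to\Lambda_g$ be a homeomorphism. There are an automorphism $\Theta$ of $G$ and a constant $D$ such that for every path $\gamma$ in $\Lambda_f$,
\begin{equation}\label{eq:theta}
\Theta([\gamma])=\alpha\,[h\circ\gamma]\,\beta
\end{equation}
for some $\alpha,\beta\in G$ of length at most $D$.
\end{lemma}

\begin{proof}
Write $[Y,B]$ for the set of homotopy classes of maps $Y\to B$. Since $B$ is a compact polyhedron, $[\,\cdot\,,B]$ turns inverse limits of compact metric spaces into direct limits, see \cite[Chapter I, \S5]{MS}. The space $\Lambda_f$ is the inverse limit of copies of $K_f$ under the map $\phi_1$, which is homotopic to the identity. As $\kappa$ is a homotopy equivalence, composition with $\lambda_f$ is a bijection $[B,B]\to[\Lambda_f,B]$. The same holds for $g$.

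So there are maps $H,H':B\to B$, which we may take to fix the vertex, such that $\lambda_g\circ h\simeq H\circ\lambda_f$ and $\lambda_f\circ h^{-1}\simeq H'\circ\lambda_g$. Then $H'\circ H\circ\lambda_f\simeq\lambda_f$, so $H'\circ H$ is homotopic to the identity, and so is $H\circ H'$. Hence $H$ induces an automorphism $\Theta$ of $G$.

A homotopy from $\lambda_g\circ h$ to $H\circ\lambda_f$ gives \eqref{eq:theta}, where $\alpha$ and $\beta$ are made of the tracks of the endpoints of $\gamma$, closing arcs, and $H$-images of closing arcs. By uniform continuity, the lifts of all these paths to the tree have bounded diameter.
\end{proof}

\begin{proposition}\label{prop:necessary}
The automorphism $\Theta$ of Lemma~\ref{lem:auto} maps $[P_f]$ onto $[P_g]$.
\end{proposition}

\begin{proof}
If a path $\gamma$ consists of regular points, then $h\circ\gamma$ avoids $W_g$ by Proposition~\ref{prop:planar}. So Lemma~\ref{lem:legal} and \eqref{eq:theta} give:
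\begin{itemize}
\item[$(*)$] the reduced word $\Theta([\gamma])$ becomes $g$-legal after deleting at most $D$ letters from each end.
\end{itemize}
Fix $w\in P_f$, and write $\Theta(w)=z\tilde wz^{-1}$ as a reduced word with $\tilde w$ cyclically reduced. Every power of $w$ is read along some closed orbit, which is regular by Lemma~\ref{lem:per}. By $(*)$, all powers of $\tilde w$ are $g$-legal. Since $\tilde w^2$ is legal, the letters of $\tilde w$ are all positive or all negative. In the first case $\tilde w\in P_g$.

Suppose they are all negative. Take an arc $A(J,s)$ with $c\in J$, and let $n$ be large. By transitivity, $J\cap(l,c)$ and $J\cap(c,r)$ contain points whose itineraries begin with words $auw^n$ and $bvw^n$ respectively. Let $x$ and $y$ be the points of $A(J,s)$ over them. Let $\gamma$ run backwards along the orbit segment of $x$ with word $auw^n$, then along $A(J,s)$ from $x$ to $y$, and then forwards along the orbit segment of $y$ with word $bvw^n$. All points of $\gamma$ are regular, and
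$$
[\gamma]=w^{-n}u^{-1}a^{-1}bvw^n
$$
is a reduced word.

By the bounded cancellation lemma \cite{Co}, there is $D'$, depending only on $\Theta$, such that at most $D'$ pairs of letters cancel between the reduced words $\Theta(w')$ and $\Theta(w'')$ whenever $w'w''$ is reduced. Hence $\Theta([\gamma])$ begins with all but the last $D'$ letters of $z\tilde w^{-n}z^{-1}$, and ends with all but the first $D'$ letters of $z\tilde w^nz^{-1}$. Put $j:=D+|z|+1$. For large $n$ this word has more than $2j$ letters, its $j$-th letter is positive, and its $j$-th letter from the end is negative. This contradicts $(*)$.

Thus $\Theta[P_f]\subset[P_g]$. The pair $h^{-1},\Theta^{-1}$ also satisfies \eqref{eq:theta}, with another constant, and this gives the opposite inclusion.
\end{proof}

\subsection{Elementary moves}
To construct homeomorphisms we use special coordinates. Choose an increasing homeomorphism $\eta:I_b\to[0,1]$ and extend it to $I$ by $\eta(x)=\eta(f_a(x))-1$, which is possible by (L1). After conjugating by $\eta$ we have
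\begin{equation}\label{eq:normal}
I=[F(0),1],\qquad c=0,\qquad f_a(x)=x+1,\qquad f_b=F,
\end{equation}
where $F:[0,1]\to\R$ is continuous and strictly increasing, and $F(x)<x$. Conversely, every such $F$ defines a map satisfying (L1).

\begin{definition}\label{def:move}
The \emph{mirror move} reflects $I$ and so exchanges the letters; its matrix is $S:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For $\eps=\pm1$ and $N\in\Z$, the move with matrix $E_{\eps,N}:=\left(\begin{smallmatrix}\eps&N\\0&1\end{smallmatrix}\right)$ replaces $F$ in \eqref{eq:normal} by
$$
\tilde F(x):=\begin{cases}F(x)-N&\text{if }\eps=1,\\ 1-F(1-x)-N&\text{if }\eps=-1.\end{cases}
$$
It is \emph{allowed} if $\tilde F(x)<x$ for all $x\in[0,1]$. The mirror move and the allowed moves are called \emph{elementary moves}.
\end{definition}

\begin{proposition}\label{prop:move}
Let $g$ be obtained from a Lorenz map $f$ by an elementary move with matrix $M$. Then $g$ is a Lorenz map, $g=M\cdot f$, and the flows on $\Lambda_f$ and $\Lambda_g$ are topologically equivalent.
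\end{proposition}

\begin{proof}
This is clear for the mirror move, so let $M=E_{\eps,N}$. Objects belonging to $g$ carry a tilde. Put $\iota(x):=x$ if $\eps=1$ and $\iota(x):=1-x$ if $\eps=-1$. For $k\in\Z$ let $\tilde k:=\eps k+N$.

\emph{Step 1: the return maps.} Let $H_k$ be the restriction of $F+k$ to
$$
Y_k:=\{x\in[0,1]:F(x)+k\in[0,1]\}.
$$
We consider only the finitely many $k$ for which $Y_k$ is non-degenerate. Then $k\ge0$, $Y_k=I_{ba^kb}$, and the maps $H_k$ are the branches of the first return of $f$ to $I_b$. The definition of $\tilde F$ gives
\begin{equation}\label{eq:conj}
\tilde Y_{\tilde k}=\iota(Y_k),\qquad \tilde H_{\tilde k}\circ\iota=\iota\circ H_k.
\end{equation}
So the first return map of $g$ to $I_b$ is transitive and has dense periodic points. The inequality $f(l)\le f(r)$ means that $F(1)-F(0)\ge1$, and the same then holds for $\tilde F$. Hence the intervals $\tilde F([0,1])+j$, $j\ge0$, cover $\tilde I$. Thus every subinterval of $\tilde I$ contains an interval which is a homeomorphic image, under an iterate of $g$, of a subinterval of $I_b$. It also contains an interval which is mapped into $I_b$ by an iterate. So $g$ satisfies (L2).

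\emph{Step 2: blocks.} A sequence $s\in\Sigma_f$ with $s_{-1}=b$ is a concatenation of \emph{blocks} $a^{k_i}b$, $i\in\Z$, where block $0$ starts at $s_0$. The sequences $\bk=(k_i)$ which arise are those for which every composition $H_{k_j}\circ\dots\circ H_{k_i}$ has a non-degenerate domain. Let $x_i=x_i(\bk)\in Y_{k_i}$ be the point common to these domains for all $j\ge i$. By \eqref{eq:conj}, the map $\bk\mapsto\tilde\bk:=(\tilde k_i)$ is a conjugacy between the block shifts of $f$ and $g$, and $x_i(\tilde\bk)=\iota(x_i(\bk))$. The automorphism $a\mapsto a^\eps$, $b\mapsto a^Nb$ has matrix $M$ and sends $a^kb$ to $a^{\tilde k}b$. Hence $g=M\cdot f$.

We write the points of $S_f$ as $(\bk,t)$ with $0\le t\le k_0+1$. The path $t\mapsto p(\bk,t)$ starts at $(F(x_0),0)$ and follows the strips $a^{k_0}b$, so it depends only on $k_0$ and $x_0$. It meets $O$ if and only if $F(x_0)\in\Z$, and then we call $x_0$ \emph{singular}. In this case it meets $O$ exactly once, at time $\frac12-F(x_0)$, and there are two possibilities:
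\begin{itemize}
\item $H_{k_0}(x_0)=0$, the side is $b$, and the time left in the block is $\frac12$;
\item $H_{k_0}(x_0)=1$, the side is $a$, and the time left in the block is $\frac32$.
\end{itemize}
(In the second case $k_0\ge1$, because $F<1$.) The singular points in $Y_k$ are endpoints of $Y_k$, and $x$ is singular for $f$ if and only if $\iota(x)$ is singular for $g$.

\emph{Step 3: the time change.} Choose increasing homeomorphisms
$$
\theta_{k,x}:[0,k+1]\to[0,\tilde k+1],
$$
depending continuously on $x\in Y_k$, with the following property. If $x$ is singular, then $\theta_{k,x}$ sends $\frac12-F(x)$ to $\frac12-\tilde F(\iota(x))$ and is affine on either side of this time. Such a family is obtained by choosing the maps at the two endpoints of $Y_k$ and interpolating linearly. Then
$$
\Psi(\bk,t):=(\tilde\bk,\theta_{k_0,x_0}(t))
$$
is a homeomorphism $S_f\to S_g$ which preserves directed flow lines and maps $Z_f$ onto $Z_g$. It preserves sides if $\eps=1$ and exchanges them if $\eps=-1$.

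\emph{Step 4: passing to the attractors.} Assume that $q(y)=q(y')$. We show with Lemma~\ref{lem:model} that $\tilde q(\Psi y)=\tilde q(\Psi y')$. Let $\tau$ be the common age of $y$ and $y'$. The case $\tau=0$ is trivial.

If $0<\tau<\infty$, then $z:=y-\tau$ and $z':=y'-\tau$ are points of $Z_f$ with the same side. By \eqref{eq:knead}, the side determines the pairs $(k_i,x_i)$ of all later blocks. It also determines the slope of the time change on the rest of the current block. Hence $\Psi y=\Psi z+\tilde\tau$ and $\Psi y'=\Psi z'+\tilde\tau$ with the same number $\tilde\tau$, which is the age of both points. Since $\Psi z$ and $\Psi z'$ have the same side, \eqref{eq:knead} gives $\tilde p(\Psi z+u)=\tilde p(\Psi z'+u)$ for all $u\ge0$. Thus $\tilde q(\Psi y)=\tilde q(\Psi y')$.

If $\tau=\infty$, write $y=(\bk,t)$ and $y'=(\bk',t')$ with $t<k_0+1$ and $t'<k_0'+1$. The common backward path in $K_f$ determines the strips that have been crossed and the positions in them. So $t=t'$, $k_i=k_i'$ for $i<0$, and $x_i=x_i'$ for $i\le0$. On all blocks with $i<0$ the time changes and the resulting paths in $K_g$ therefore agree. If $k_0=k_0'$, they agree on block $0$ as well. If $k_0\ne k_0'$, then $x_0\in Y_{k_0}\cap Y_{k_0'}$ is singular, and $t<\frac12-F(x_0)$ because the age is infinite. The maps $\theta_{k_0,x_0}$ and $\theta_{k_0',x_0}$ coincide on $[0,\frac12-F(x_0)]$, and the two paths in $K_g$ starting at $(\tilde F(\iota(x_0)),0)$ coincide until they reach $O$. In both cases $\Psi y$ and $\Psi y'$ have infinite age and the same backward path, as required.

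The map $\Psi^{-1}$ has the same form as $\Psi$, for the move with matrix $M^{-1}$. So the converse implication holds too. Since $q$ and $\tilde q$ are quotient maps, $\Psi$ induces a homeomorphism $\Lambda_f\to\Lambda_g$, and this homeomorphism preserves directed orbits.
\end{proof}

\begin{lemma}\label{lem:allowed}
If $E_{\eps,N}C_f\subset(0,\infty)^2$, then the move with matrix $E_{\eps,N}$ is allowed.
\end{lemma}

\begin{proof}
We keep the notation of the previous proof and put $d(x):=x-F(x)>0$. Then $\iota(x)-\tilde F(\iota(x))=\eps d(x)+N$, so we must show that $\eps d+N$ is positive. Take a periodic orbit of $f$ with word $w$, and let $x_i$ be its successive points in $I_b$. From $x_{i+1}=F(x_i)+k_i$ we get $\sum d(x_i)=\sum k_i=|w|_a$. Therefore
$$
\sum_i(\eps d(x_i)+N)=\eps|w|_a+N|w|_b>0,
$$
and $\eps d+N$ is positive somewhere.

If it is not positive everywhere, then it has a zero $x\in[0,1]$. Then $k:=d(x)=-\eps N$ is a positive integer, and $x$ is a fixed point of the increasing map $F+k$. For each $n$, a small relative neighbourhood of $x$ in $[0,1]$ stays in $[0,1]$ for $n$ iterates of this map, also when $x$ is $0$ or $1$. So $a^kb\in P_f$ and $(k,1)\in C_f$. But $E_{\eps,N}$ sends this vector to $(0,1)$, contrary to the assumption.
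\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:main}
For Lorenz maps $f$ and $g$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda_f$ and $\Lambda_g$ are homeomorphic;
\item[(ii)] $g=M\cdot f$ for some $M\in\GL_2(\Z)$;
\item[(iii)] $g$ is obtained from $f$ by finitely many elementary moves;
\item[(iv)] the flows on $\Lambda_f$ and $\Lambda_g$ are topologically equivalent.
\end{itemize}
Moreover, for $M\in\GL_2(\Z)$ the Lorenz map $M\cdot f$ exists if and only if $MC_f\subset(0,\infty)^2$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:necessary} gives (i)$\Rightarrow$(ii), Proposition~\ref{prop:move} gives (iii)$\Rightarrow$(iv), and (iv)$\Rightarrow$(i) is trivial. Call $M\in\GL_2(\Z)$ \emph{good} if $MC_f\subset(0,\infty)^2$. If $M\cdot f$ exists, then $M$ is good, because $MC_f=C_{M\cdot f}$. It remains to show that for every good $M$ the map $M\cdot f$ exists and is obtained from $f$ by elementary moves.

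This is true for the identity matrix. Suppose it is true for $M$, and let $M'$ be good with $M'=SM$ or $M'=E_{\eps,N}M$. Then it is true for $M'$, by Lemma~\ref{lem:allowed} and Proposition~\ref{prop:move} applied to $M\cdot f$. Two matrices in $\GL_2(\Z)$ with the same second row differ by a left factor $E_{\eps,N}$. So it suffices to connect the identity to $M$ through good matrices, by steps which either exchange the rows or keep the second row.

Let $V$ be the set of primitive integer row vectors which are positive on $C_f$. A matrix in $\GL_2(\Z)$ is good if and only if both its rows lie in $V$. We claim that any $u,u'\in V$ are joined by a chain $u=u_0,\dots,u_n=u'$ in $V$ with $|\det(u_{i-1},u_i)|=1$ for all $i$.

We use induction on $\Delta:=|\det(u,u')|$. If $\Delta=0$, then $u=u'$ because $-u\notin V$. The case $\Delta=1$ is immediate. If $\Delta>1$, then there is a non-zero integer vector $u''=\alpha u+\beta u'$ with $0\le\alpha,\beta<1$, and we can take it primitive. Since $u$ and $u'$ are primitive, $\alpha,\beta>0$. So $u''\in V$, and its determinants with $u$ and $u'$ have absolute values $\beta\Delta<\Delta$ and $\alpha\Delta<\Delta$. The claim follows.

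Take such a chain from $u_0=(0,1)$ to the second row $u_n$ of $M$. Start with the identity matrix. For $i=1,\dots,n$, replace the first row by $u_i$ and then exchange the rows. Finally replace the first row by that of $M$. All the matrices met on the way are good.
\end{proof}

\begin{remark}
Each homeomorphism class thus contains only countably many kneading invariants, and the $\GL_2(\Z)$-orbit of the rotation cone is a topological invariant of the attractor. The equivalences in (iv) are defined on the attractors only. We do not claim that they extend to $\R^3$.
\end{remark}

\begin{problem}
Are the flows on two homeomorphic singular hyperbolic attractors in dimension three, each containing a singularity, always topologically equivalent?
\end{problem}

\subsubsection{Markov maps}
A single move with $\eps=-1$ can change the kneading invariant and the entropy of a classical map while keeping it classical.

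\begin{corollary}\label{cor:markov}
There are classical Lorenz maps $f$ and $g$ with kneading invariants
$$
\big((abba)^\infty,(baaabaa)^\infty\big)\quad\text{and}\quad\big((abb)^\infty,(baaaba)^\infty\big),
$$
and constant slopes $1.60\ldots$ and $1.70\ldots$, such that $\Lambda_f$ and $\Lambda_g$ are homeomorphic.
\end{corollary}

\begin{proof}
Let $F$ take the values $-\frac{11}4,-2,-1,0,\frac12$ at $0,\frac14,\frac12,\frac34,1$ and be affine in between. Define $f$ by \eqref{eq:normal}. Its first return map to $[0,1]$ is expanding and sends the four quarters onto $[\frac14,1]$, $[0,1]$, $[0,1]$ and $[0,\frac12]$. This is a Markov map with a primitive transition matrix, so $f$ is a Lorenz map.

The move $E_{-1,3}$ gives $\tilde F(x)=-2-F(1-x)$, with values $-\frac52,-2,-1,0,\frac34$ at the same points. It is allowed, so the resulting map $g$ has an attractor homeomorphic to $\Lambda_f$. The orbits of $c=0$ from the left and from the right are
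\begin{align*}
f:&\quad 0,1,\tfrac12,-1,0 &&\text{and}\quad 0,-\tfrac{11}4,-\tfrac74,-\tfrac34,\tfrac14,-2,-1,0,\\
g:&\quad 0,1,\tfrac34,0 &&\text{and}\quad 0,-\tfrac52,-\tfrac32,-\tfrac12,\tfrac12,-1,0.
\end{align*}
This gives the kneading invariants. It also shows that $l<f(l)<c<f(r)<r$, and likewise for $g$.

For both maps, finitely many images of any interval cover the whole domain. By Parry's theorem \cite{Pa} on such strongly transitive maps, they are conjugate to maps of constant slope. If the slope is $1/z$, then expanding $c$ along its two itineraries gives $\sum_{n\geq0}(\nu_{b,n}-\nu_{a,n})z^n=0$, where we read $a=0$ and $b=1$. This equation reduces to $1-z-z^2+z^9=0$ for $f$, and to $1-z-z^2-z^5=0$ for $g$. Each has a single root in $(0,1)$, namely $0.624\ldots$ and $0.586\ldots$ respectively. Both slopes exceed $\sqrt2$.
\end{proof}

\subsubsection{Sturmian maps}
Call $f$ \emph{Sturmian} if both endpoints of $\Rot(f)$ are irrational. For these maps the rotation cone carries all the information.

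\begin{corollary}\label{cor:sturm}
Let $f$ be Sturmian. Then $\Lambda_f$ and $\Lambda_g$ are homeomorphic if and only if $C_g=MC_f$ for some $M\in\GL_2(\Z)$.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem~\ref{thm:main}. If it holds, then $M\cdot f$ exists and has the same rotation interval as $g$. The endpoints of this interval are irrational, so $g=M\cdot f$ by Lemma~\ref{lem:rot}.
\end{proof}

\begin{corollary}\label{cor:borel}
There are pairwise different classical Lorenz maps $f,f_1,f_2,\dots$ with homeomorphic attractors such that the kneading invariants of $f_n$ converge to that of $f$. Furthermore, no real-valued Borel function of the kneading invariant is a complete topological invariant for the attractors of classical maps.
\end{corollary}

\begin{proof}
We regard a rotation interval as the ordered pair of directions bounding its cone. By Lemma~\ref{lem:open}, there is a non-empty open set $U$ of pairs which are all realised by classical maps. Let $U'\subset U$ be the set of pairs of irrational directions. By Lemma~\ref{lem:rot}, the kneading invariant is a continuous function of the pair in $U'$. If $M\in\SL_2(\Z)$ maps one pair in $U'$ to another, then $M$ or $-M$ maps the first cone onto the second. So the attractors are homeomorphic by Corollary~\ref{cor:sturm}.

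The action of $\SL_2(\Z)$ on pairs of points of the projective line is ergodic for Lebesgue measure \cite{He}. In particular, almost every pair in $U'$ has a dense orbit, which gives the first statement. Ergodicity also implies that every Borel topological invariant is constant almost everywhere on $U'$. Since the homeomorphism classes are countable, such an invariant is not complete.
\end{proof}

\subsubsection{Symmetric maps}
The symmetric Lorenz maps of constant slope on $[0,1]$ are
\begin{equation}\label{eq:sym}
f_s(x):=\begin{cases}s(x-\frac12)+1&\text{if }x<\frac12,\\ s(x-\frac12)&\text{if }x>\frac12.\end{cases}
\end{equation}
They are classical for $\sqrt2<s<2$. They are pairwise non-conjugate, since the entropy of $f_s$ is $\log s$. By symmetry, $S\cdot f_s=f_s$ and $\Rot(f_s)=[\rho_s,1-\rho_s]$ for some $\rho_s$.

\begin{theorem}\label{thm:sym}
Let $s\ne t$ belong to $(\sqrt2,2)$. Then $\Lambda_{f_s}$ and $\Lambda_{f_t}$ are homeomorphic if and only if $\rho_s$ is a quadratic irrational and $C_{f_t}=MC_{f_s}$ for some $M\in\GL_2(\Z)$. The set of such pairs $(s,t)$ is countable. It contains the pair with
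$$
\rho_s=\frac12-\frac1{2\sqrt{69}},\qquad \rho_t=\frac12-\frac3{2\sqrt{69}}.
$$
\end{theorem}

\begin{proof}
The condition is sufficient by Corollary~\ref{cor:sturm}. Conversely, let $f_t=M\cdot f_s$. Both cones are $S$-invariant, so $T:=SM^{-1}SM\in\SL_2(\Z)$ maps $C_{f_s}$ onto itself. If $T$ is the identity, then $M$ commutes with $S$. So $M=\left(\begin{smallmatrix}m&n\\n&m\end{smallmatrix}\right)$ with $m^2-n^2=\pm1$. As $MC_{f_s}$ lies in the positive quadrant, $M$ is the identity or $S$. Then $f_t=f_s$, which was excluded.

Hence $T$ is not the identity. By Lemma~\ref{lem:symrot}, $C_{f_s}$ has two different boundary rays. Since $T$ preserves orientation, it preserves each of them. So $T$ has two different positive eigenvalues, and these rays are its eigendirections. The eigendirections of a hyperbolic element of $\SL_2(\Z)$ are quadratic irrational. Thus $\rho_s$ is a quadratic irrational, and so is $\rho_t$. By Lemma~\ref{lem:rot} they determine $s$ and $t$, so there are only countably many pairs.

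By Lemma~\ref{lem:symrot}, the two displayed values are attained. The corresponding cones are the parts of the positive quadrant where
$$
Q(x,y):=-17x^2+35xy-17y^2\quad\text{and}\quad Q'(x,y):=-5x^2+13xy-5y^2
$$
respectively are non-negative. We have $Q'(9x-7y,4x-3y)=Q(x,y)$, and the matrix $\left(\begin{smallmatrix}9&-7\\4&-3\end{smallmatrix}\right)\in\SL_2(\Z)$ sends $(1,1)$ to $(2,1)$. So it maps the first cone onto the second.
\end{proof}

\begin{problem}
Is every self-homeomorphism of $\Lambda_f$ for which the automorphism $\Theta$ of Lemma~\ref{lem:auto} is inner isotopic to the identity?
\end{problem}

\appendix
\section{Rotation intervals}\label{app}

This appendix consists of standard rotation theory, cf.\ \cite{Mi,ALMT}, in the form used above. Take $I=[0,1]$. Put $\bar f:=f_a$ on $[0,c]$ and $\bar f:=f_b+1$ on $[c,1)$, and
$$
\bar f_-:=\min\{\bar f,f(0)+1\},\qquad \bar f_+:=\max\{\bar f,f(1)\}\qquad\text{on }[0,1).
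$$
Extend the three maps to $\R$ so that they commute with $x\mapsto x+1$. Whenever $f(0)\le f(1)$, even without (L1) and (L2), the maps $\bar f_\pm$ are continuous and non-decreasing. So they have rotation numbers $\rho_\pm$, which depend continuously on $\bar f_\pm$.

\begin{lemma}\label{lem:rot}
For every Lorenz map, $\Rot(f)=[\rho_-,\rho_+]$. If $\rho_-$ is irrational, then for each $n$ the letter $b$ occurs $\lfloor n\rho_-\rfloor$ times among the first $n$ letters of the itinerary of $0$. If $\rho_+$ is irrational, then the letter $a$ occurs $\lfloor n(1-\rho_+)\rfloor$ times among the first $n$ letters of the itinerary of $1$. In particular, a Sturmian map is determined by its rotation interval.
\end{lemma}

\begin{proof}
If $x\in[0,1)$ has an itinerary beginning with a word $w$ of length $n$, then $|w|_b=\lfloor\bar f^n(x)\rfloor$. Since $\bar f_-^n\le\bar f^n\le\bar f_+^n$, every admissible word of length $n$ satisfies $n\rho_--2\le|w|_b\le n\rho_++2$. Hence $\Rot(f)\subset[\rho_-,\rho_+]$. The map $\bar f$ has degree one and only downward jumps. For such maps, every rational in $(\rho_-,\rho_+)$ is the rotation number of an orbit which is periodic modulo $1$, see \cite{Mi}. At most one of these orbits passes through $c$, and the others are periodic orbits of $f$. This proves the first statement.

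The maps $\bar f_-$ and $\bar f$ agree outside the translates of the interval $[z,1]$ on which $\bar f_-$ equals $f(0)+1$. If the $\bar f_-$-orbit of $0$ entered such a translate at a positive time, then $f(0)$ would be periodic modulo $1$ and $\rho_-$ would be rational. So for irrational $\rho_-$ this orbit is an $\bar f$-orbit, and it avoids $c$ modulo $1$. For a non-decreasing lift with irrational rotation number we have $\lfloor\bar f_-^n(0)\rfloor=\lfloor n\rho_-\rfloor$. The statement about $\rho_+$ follows by reflection.
\end{proof}

\begin{lemma}\label{lem:open}
There is $\delta>0$ such that every interval $[\rho,1-\rho']$ with $0<\rho,\rho'<\delta$ is the rotation interval of a classical Lorenz map.
\end{lemma}

\begin{proof}
For $(u,v)\in[0,\frac14]^2$ let $c=\frac12$ and
$$
f_a(x):=1-(1-u)(1-2x)^{19/20},\qquad f_b(x):=(1-v)(2x-1)^{19/20}.
$$
These branches have the form produced by a linear saddle followed by an affine return. Their derivative is at least $\frac32\cdot\frac{19}{20}>\sqrt2$, so the map is classical if $u,v>0$. The function $\rho_-$ is continuous and non-negative on the square. It vanishes exactly when $\bar f_-$ has a fixed point, that is, when $u=0$. Similarly $1-\rho_+\geq0$ vanishes exactly when $v=0$. By compactness there is $\delta>0$ such that $\rho_-\ge\delta$ for $u=\frac14$, and $1-\rho_+\ge\delta$ for $v=\frac14$. By the Poincar\'e--Miranda theorem, $(\rho_-,1-\rho_+)$ takes every value in $(0,\delta)^2$, necessarily at a point with $u,v>0$.
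\end{proof}

\begin{lemma}\label{lem:symrot}
For the maps \eqref{eq:sym} we have $\{\rho_s:\sqrt2<s<2\}=(0,\frac12)$.
\end{lemma}

\begin{proof}
The number $\rho_s=\rho_-$ is defined and continuous for $s\in[\sqrt2,2]$. It is at most $\frac12$, and it vanishes exactly for $s=2$. So it suffices to show that $\rho_s=\frac12$ exactly for $s=\sqrt2$.

We have $\rho_s=\frac12$ if and only if $\bar f_-^2(x)=x+1$ for some $x$. This means that there is $x\in[0,c)$ with $f_a(x)\ge c$ and
$$
\min\{f_b(f_a(x)),f_s(0)\}=x.
$$
The map $f_b\circ f_a$ is affine with slope $s^2>1$ and fixed point $x_*=\frac{s}{2(s+1)}$. Any solution therefore satisfies $x_*\le x\le f_s(0)$. Conversely, $x_*$ is a solution if $x_*\le f_s(0)$. Since $f_s(0)=1-\frac s2$, this inequality is equivalent to $s^2\le2$.
\end{proof}

\end{document}
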